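\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S^1}
\newcommand{\E}{\mathbb E}
\newcommand{\sP}{\mathsf P}
\newcommand{\sE}{\mathsf E}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\fF}{\mathfrak F}
\newcommand{\eps}{\varepsilon}

\title[Line defects for Liouville CFT]{Line defects for Liouville conformal field theory: existence, critical coupling and fusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

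\begin{abstract}
We determine when the line defect $\exp(\nu\int_\Sigma e^{a\Phi})$ exists in Liouville conformal field theory, for all $\gamma\in(0,2)$. The marginal exponent gives a family of conformal defects that exists below a positive and finite critical coupling $\nu_*$, and not above it. This coupling depends neither on the curve nor on the insertions, and we compute its semi-classical limit. Relevant defects exist at every coupling, and irrelevant ones at no attractive coupling.

We then prove that two marginal defects fuse without Casimir energy when their couplings add up to less than $\nu_*$, and with a Casimir energy when they add up to more. The corresponding threshold for cusps is $\nu_*/2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The setting: line defects in Liouville theory}

\subsubsection{Liouville conformal field theory}
Liouville conformal field theory (CFT) describes a random field $\Phi$ on a surface, with formal weight $e^{-S_L}$, where
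\[
S_L(\varphi)=\frac1{4\pi}\int\Big(|\partial_g\varphi|^2+QR_g\varphi+4\pi\mu e^{\gamma\varphi}\Big)\,{\rm dv}_g,\qquad Q=\frac\gamma2+\frac2\gamma .
\]
Here $\gamma\in(0,2)$ and $\mu>0$. Its local observables are the vertex operators $V_\alpha=e^{\alpha\Phi}$, of conformal weight $\Delta_\alpha=\frac\alpha2(Q-\frac\alpha2)$. The theory also has extended observables. Conformal boundaries and topological lines are well understood in physics, but much less is known about other line defects.

\subsubsection{Localized cosmological constants}
Abdalla, Chandra and Wang~\cite{ACW} recently introduced the defects
\begin{equation}\label{eq:defect}
\mathbf D^a_\nu(\Sigma)=\exp\Big(\nu\int_\Sigma e^{a\Phi}\,|dz|\Big),
\end{equation}
which place a cosmological constant on a curve $\Sigma$. The defect is called relevant, marginal or irrelevant according to whether $2\Delta_a$ is smaller than, equal to or larger than $1$. The marginal exponent is
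\begin{equation}\label{eq:beta}
\beta\coloneqq Q-\sqrt{Q^2-2},\qquad\text{so that}\qquad Q=\frac1\beta+\frac\beta2,\quad \beta<\frac\gamma2,\quad\beta<2-\sqrt2 .
\end{equation}
The two cases studied in~\cite{ACW} are $a=\beta$, which is found to be exactly marginal in perturbation theory, and $a=\frac\gamma2$, which is slightly irrelevant. Correlations, fusion and cusps are analysed there to leading order in $\nu$, and a strongly coupled regime is analysed as $\gamma\to0$. In that limit the metric $e^{\gamma\Phi}|dz|^2$ has curvature $-\pi\mu\gamma^2$, and the geodesic curvatures of $\Sigma$ seen from its two sides add up to $\pi\nu\gamma^2/2$. A different defect, linear in $\Phi$, was considered earlier in~\cite{CHM}.

\subsection{The probabilistic approach}
Liouville CFT was constructed by David, Kupiainen, Rhodes and Vargas~\cite{DKRV} from Gaussian multiplicative chaos, and solved in~\cite{KRV,GKRV}. As observed in~\cite{ACW}, multiplicative chaos also gives a meaning to the integral in~\eqref{eq:defect}. This defines the defect when $\nu\le0$.

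The strongly coupled geometries of~\cite{ACW} require the attractive sign $\nu>0$, and there the existence of the defect is a real question. The chaos on $\Sigma$ has polynomial tails under the free field. Its exponential can therefore be integrable only if the bulk potential, which does not charge $\Sigma$, compensates for it at all scales.

The closest mathematical results concern quotients of chaos measures. Yichao Huang~\cite{HuangYi} bounds moments of bulk/boundary quotients. Yulai Huang~\cite{HuangYu} estimates tails of ratios of chaos measures, with negative boundary cosmological constants among the motivations. For the boundary theory of~\cite{HRV}, the exact law of the area of the quantum disk~\cite{AG,ARS} points to the threshold $\sqrt{\mu/\sin(\pi\gamma^2/4)}$. No exact solution is available for~\eqref{eq:defect}, and to our knowledge its existence was not known for any $\nu>0$.

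\subsubsection{Contribution of the present paper}
We answer this question, except at the critical coupling itself:
\begin{enumerate}
\item the marginal defect exists, and is conformal, below a universal critical coupling, and diverges above it;
\item we identify this coupling in the semi-classical limit;
\item relevant defects always exist, while irrelevant ones, including $a=\frac\gamma2$, diverge for all $\nu>0$;
\item we locate the couplings at which fusion and cusps become singular.
\end{enumerate}

\subsection{Main results and method of proof}

\subsubsection{Definition of the correlation functions}
We work on the Riemann sphere, with distinct insertions $z_1,\dots,z_N\in\C$ whose weights satisfy the Seiberg bounds $\alpha_k<Q$ and $s\coloneqq\sum_k\alpha_k-2Q>0$. Put $\mathbf V=\prod_kV_{\alpha_k}(z_k)$, and let $\mathbf P$ be the law of the Liouville field with these insertions (see Section~\ref{sec:def}).

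An analytic arc is the image of $[0,1]$ under a conformal map defined near $[0,1]$. We call $\Sigma$ \emph{admissible} if it is a non-empty finite union of disjoint analytic arcs and analytic Jordan curves in $\C\setminus\{z_1,\dots,z_N\}$. For $a\in(0,1)$ let $L^a(\Sigma)$ be the chaos $\int_\Sigma e^{a\Phi}|dz|$. We write $L=L^\beta$ and set
\[
\langle\mathbf D^a_\nu(\Sigma)\mathbf V\rangle\coloneqq\langle\mathbf V\rangle\,\mathbf E\big[e^{\nu L^a(\Sigma)}\big]\in(0,\infty].
\]

\subsubsection{Existence and the critical coupling}
\begin{theorem}\label{thm:main}
For each $\gamma\in(0,2)$ there is a constant $\kappa_*(\gamma)\in(0,\infty)$ such that, with $\nu_*\coloneqq\kappa_*(\gamma)\mu^{\beta/\gamma}$, the following holds for all insertions and every admissible $\Sigma$.
\begin{enumerate}
\item $\langle\mathbf D^\beta_\nu(\Sigma)\mathbf V\rangle$ is finite for $\nu<\nu_*$ and infinite for $\nu>\nu_*$. It extends holomorphically to $\Re\nu<\nu_*$. There, for M\"obius maps $f$ that keep $\Sigma$ and the insertions in $\C$,
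\[
\Big\langle\mathbf D^\beta_\nu(f(\Sigma))\prod_kV_{\alpha_k}(f(z_k))\Big\rangle=\prod_k|f'(z_k)|^{-2\Delta_{\alpha_k}}\langle\mathbf D^\beta_\nu(\Sigma)\mathbf V\rangle .
\]
\item If $0<a<\beta$, then $\langle\mathbf D^a_\nu(\Sigma)\mathbf V\rangle$ is finite for all $\nu\in\R$.
\item If $\beta<a<1$, then $\langle\mathbf D^a_\nu(\Sigma)\mathbf V\rangle$ is infinite for all $\nu>0$.
\end{enumerate}
\end{theorem}

In probabilistic terms, $\limsup_{t\to\infty}\frac1t\log\mathbf P(L(\Sigma)>t)=-\nu_*$, however short $\Sigma$ is.

\begin{theorem}\label{thm:semi}
We have $\lim_{\gamma\to0}\gamma\,\kappa_*(\gamma)=4/\sqrt\pi$.
\end{theorem}

For $\mu=1/(\pi\gamma^2)$, which gives curvature $-1$, this says that $\pi\nu_*\gamma^2/2\to2$. So the theory breaks down when the classical defect becomes a horocycle on both sides. Classical solutions with a larger curvature jump, such as two hyperbolic disks glued along a circle, correspond to couplings at which the path integral diverges.

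\subsubsection{Fusion and cusps}
Let $\Sp=\R/2\pi\Z$. Let $\Sigma$ be an admissible Jordan curve, and let $f$ map a neighborhood of $\{0\}\times\Sp$ in the flat cylinder conformally onto a neighborhood of $\Sigma$, with $f(\{0\}\times\Sp)=\Sigma$. Put $\Sigma^\eps=f(\{\eps\}\times\Sp)$.

\begin{theorem}\label{thm:fusion}
Let $\nu_1,\nu_2\in(0,\nu_*)$ and $Z_\eps=\mathbf E[e^{\nu_1L(\Sigma)+\nu_2L(\Sigma^\eps)}]$.
\begin{enumerate}
\item If $\nu_1+\nu_2<\nu_*$, then $Z_\eps\to\mathbf E[e^{(\nu_1+\nu_2)L(\Sigma)}]$ as $\eps\to0$.
\item If $\nu_1+\nu_2>\nu_*$, there are $c,C>0$ such that $c/\eps\le\log Z_\eps\le C/\eps$ for all small $\eps>0$.
\end{enumerate}
\end{theorem}

Thus the Casimir energy, which is the coefficient of $-1/\eps$ in $\log Z_\eps$, vanishes identically at weak coupling, and no renormalization is needed in the fusion rule.

\begin{theorem}\label{thm:cusp}
If $\nu<\nu_*/2$, then $\mathbf E[e^{\nu L(\Sigma)+\nu L(\Sigma')}]<\infty$ for any two admissible $\Sigma,\Sigma'$, whether they form corners, cross or are tangent.

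If $\nu>\nu_*/2$, there is $\vartheta_0>0$ such that this expectation is infinite whenever $\Sigma,\Sigma'$ are two segments issued from a common point at an angle $\vartheta<\vartheta_0$.
\end{theorem}

\subsubsection{Method of proof}
The lower bound on $\nu_*$ comes from viewing the defect as a boundary term. Classically, for a field that tends to $-\infty$ away from the line $\tau=0$,
\[
e^{\frac\gamma2\varphi(0)}=-\int_0^\infty\frac\gamma2\,\partial_\tau\varphi\;e^{\frac\gamma2\varphi}\,d\tau\le\frac\gamma2\sqrt{\frac\pi\mu}\int_0^\infty\Big(\frac{(\partial_\tau\varphi)^2}{4\pi}+\mu e^{\gamma\varphi}\Big)d\tau .
\]
We prove a quantum version of this integration by parts, with It\^o's formula in the distance to the defect. The upper bound comes from explicit Gaussian trial laws. Both arguments take place on a cylinder, in Section~\ref{sec:critical}.

A comparison principle, proved in Section~\ref{sec:comparison}, transfers them to all curves and insertions with an arbitrarily small loss in $\nu$. Its constants do not depend on the defect, which yields the results on fusion and cusps in Section~\ref{sec:fusion}.

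\subsection{Some perspectives}
We do not determine $\kappa_*(\gamma)$ at fixed $\gamma$, nor what happens at $\nu=\nu_*$. The convergence of $\eps\log Z_\eps$ in Theorem~\ref{thm:fusion}(2) is also left open. Above $\nu_*$ one may fix $L(\Sigma)$ instead of $\nu$. It would be interesting to compare the resulting theory with the fixed-length interfaces of~\cite{ACW}.

\section{Probabilistic definition of the correlation functions}\label{sec:def}

\subsection{The free field and its chaos measures}
Let $D$ be a bounded open subset of the plane or of the cylinder $\R\times\Sp$. We denote by $X^D$ the Dirichlet Gaussian free field (GFF) in $D$, with covariance
\[
G_D(z,z')=\log\frac{r_D(z)}{|z-z'|}+o(1)\quad\text{as }z'\to z .
\]
Its Cameron--Martin norm is $\|h\|_\nabla^2=\frac1{2\pi}\int|\nabla h|^2$. The symbol $\E$ is reserved for Gaussian expectations, and $\|h\|_Z=\sup_Z|h|$.

Let $\varphi$ be locally a GFF plus a continuous function, with circle averages $\varphi_\eps$. The measures
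\[
A_\varphi(dz)=\lim_{\eps\to0}\eps^{\gamma^2/2}e^{\gamma\varphi_\eps(z)}d^2z,\qquad L^a_\varphi(dz)=\lim_{\eps\to0}\eps^{a^2/2}e^{a\varphi_\eps(z)}|dz|
\]
exist as limits in probability, the second along any analytic curve~\cite{DS,Ber}. For $\varphi=X^D+h$ their expectations have densities $e^{\gamma h}r_D^{\gamma^2/2}$ and $e^{ah}r_D^{a^2/2}$. Since $a<1$, the second limit holds in $L^2$ for $X^D$. It follows that $L^a$ is continuous in probability under smooth deformations of the curve.

For a conformal map $f$ put $f^*\varphi=\varphi\circ f+Q\log|f'|$. As the chaos does not depend on the regularization~\cite{Ber,Sha},
\begin{equation}\label{eq:cov}
A_\varphi(f(B))=A_{f^*\varphi}(B),\qquad L^a_\varphi(f(I))=\int_I|f'|^{1-2\Delta_a}\,dL^a_{f^*\varphi}.
\end{equation}
In particular $L=L^\beta$ is conformally invariant.

\subsection{Liouville measures}
Let $|z|_+=\max(1,|z|)$, and let $X$ be the centered Gaussian field on $\C$ with covariance $G(z,z')=\log\frac{|z|_+|z'|_+}{|z-z'|}$. Then $\mathbf P$ is the law of
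\[
\Phi=\mathbf c+X-2Q\log|\cdot|_++\sum_k\alpha_kG(\cdot,z_k)
\]
under $e^{s\mathbf c}d\mathbf c\otimes\mathrm{Law}(X)$ weighted by $e^{-\mu A_\Phi(\C)}$ and normalized. By~\cite{DKRV} (see~\cite{KRV} for this choice of metric) the normalizing constant is positive and finite, and it equals $\langle\mathbf V\rangle$ up to an explicit factor. For a M\"obius map $f$, the pull-back $f^*$ sends the law with insertions $f(z_k)$ to the law with insertions $z_k$, and $\langle\mathbf V\rangle$ is covariant with weights $\Delta_{\alpha_k}$. After a dilation we may assume that all curves lie in the unit disk $\D$.

For $W\subset D$ and a function $b$ on $D$, let $P^W_{D,b}$ be the law of $X^D+b$ weighted by $e^{-\mu A(W)}$ and normalized. We abbreviate $P_{D,b}=P^D_{D,b}$. The normalizing constant is at most $1$. For harmonic $b$ we always assume that
\[
v(b)\coloneqq\int_De^{\gamma b}r_D^{\gamma^2/2}<\infty .
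\]

By a \emph{Liouville measure $\sP$ with domain $\Omega$} we mean either $\mathbf P$, with $\Omega=\D\setminus\{z_k\}$, or $P^W_{D,0}$, with $\Omega=W$ open. A \emph{chart} is an injective holomorphic map from a planar open set into $\Omega$. The Markov property of the GFF and~\eqref{eq:cov} give the following.

\smallskip\noindent\textbf{Markov property.}
Let $f_1,\dots,f_m$ be charts defined near $\overline U$, with disjoint images. Given $\varphi$ outside $\bigcup_jf_j(U)$, the fields $f_j^*\varphi$ on $U$ are independent with laws $P_{U,b_j}$. Here $b_j$ is the harmonic extension of the boundary values of $f_j^*\varphi$, and $v(b_j)<\infty$ almost surely.

\subsection{Some standard inequalities}
A functional is \emph{increasing} if it is a limit in probability of continuous non-decreasing functions of finitely many averages of the field against non-negative test functions. Examples are $A(B)$, $L^a(I)$, and $\varphi(\varrho)$ for a positive measure $\varrho$ of finite energy.

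\smallskip\noindent\textbf{FKG inequality.}
Bounded increasing functionals of $X^D$ are positively correlated~\cite{Pitt}. The same holds under $P^V_{U,b}$ when $V\Subset U$ are smooth and $b$ is continuous. This is the lattice argument of~\cite{GRS}. The discrete GFF weighted by one-site factors satisfies the FKG lattice condition. The discrete field and its chaos converge jointly in law to the continuum ones (see~\cite{RV,Sha}), and positive association passes to the limit.

\smallskip\noindent\textbf{Log-concavity.}
For $\lambda\geq0$ the map $u\mapsto\E\exp(-\int\lambda e^u\,dA_{X^D})$ is log-concave in the function $u$. Indeed, if $X^D$ is replaced by finitely many terms of an orthonormal expansion, the integrand is jointly log-concave in $u$ and the Gaussian variables. Pr\'ekopa's theorem~\cite{Pre} applies, and one passes to the limit.

\smallskip\noindent\textbf{Entropy inequality.}
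For probability measures $\sP,\sQ$ we have $\log\sE[e^\Psi]\ge\sE_\sQ[\Psi]-H(\sQ|\sP)$, where $H$ is the relative entropy.

\begin{lemma}\label{lem:disk}
There are $c,C>0$ such that for every disk $B=B(z,r)$ and every harmonic function $b$ on $B$,
\[
\E\big[e^{-\mu A_{X^B+b}(B)}\big]\le C\exp\big(-c\,(b(z)+Q\log r)_+^2\big).
\]
\end{lemma}
\begin{proof}
Keep only the area of $B(z,r/2)$. The resulting expectation is log-concave in $b$ and invariant under rotations about $z$. So it can only increase when $b$ is replaced by its rotational average, which is the constant $b(z)$. By scaling it then equals $\E\exp(-\mu e^{\gamma(b(z)+Q\log r)}A_{X^\D}(\frac12\D))$. By~\cite[Lemma 4.5]{DS}, the probability that $\log A_{X^\D}(\frac12\D)<-t$ is at most $e^{-ct^2}$ for large $t$. The claim follows.
\end{proof}

\section{A comparison principle}\label{sec:comparison}

\subsection{Harmonic majorants}
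The bulk potential makes large positive values of the field more costly than any Gaussian weight. We use this in the following form.

\begin{lemma}\label{lem:major}
Let $D\subset\C$ be bounded, open and smooth. Let $\Gamma$ be a union of components of $\partial D$, $O$ a neighborhood of $\Gamma$, and $Z\subset D$ compact. Denote by $\omega_z$ the restriction to $\Gamma$ of the harmonic measure of $D$ seen from $z$.

Let $f_1,\dots,f_m$ be charts on $O$ with disjoint images, and put $\varphi_j=f_j^*\varphi$ and $b_j(z)=\varphi_j(\omega_z)$. For every $\Lambda>0$ there are random harmonic functions $\hat b_j\ge b_j$ on $D$ such that
\[
\sE\Big[\exp\Big(\Lambda\sum_j\|\hat b_j\|_Z^2\Big)\Big]\le C^m .
\]
If $\sP=P^W_{D',0}$ for some $D'$ and the charts have the form $w\mapsto\delta_jw+w_j$, then $C$ depends neither on $m$ nor on the charts.
\end{lemma}

\begin{proof}
Tile the plane by squares of small side $2r$. Let $S_1,\dots,S_n$ be those that meet $\Gamma$, so that $n\le C/r$. Let $B_i$ be the disk inscribed in $S_i$ and $\sigma_i$ the uniform probability measure on $\partial B_i$. The function $k_i(z)=\omega_z(S_i)$ is non-negative and harmonic on all of $D$. On compact subsets of $D$ the density of $\omega_z$ is bounded, so $\sum_ik_i(z)^2\le Cr$ there. Put
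\[
u_{ij}=\varphi_j(\sigma_i),\qquad \varrho_z=\omega_z-\sum_ik_i(z)\sigma_i,\qquad \hat b_j=b_j+\sum_ik_i\,(u_{ij})_-\ \ge b_j .
\]
Then $\hat b_j(z)=\varphi_j(\varrho_z)+\sum_ik_i(z)(u_{ij})_+$. Hence, with $N_j=\sup_{z\in Z}|\varphi_j(\varrho_z)|$,
\begin{equation}\label{eq:major}
\|\hat b_j\|_Z^2\le2N_j^2+Cr\sum_i(u_{ij})_+^2 .
\end{equation}

We first bound the $N_j$ under the unweighted Gaussian law, with $\mathbf c$ fixed in the case of the sphere. The trace and Poincar\'e inequalities give
\[
\int_{\Gamma\cap S_i}|h-\sigma_i(h)|\,|dz|\le Cr\|\nabla h\|_{L^2(3S_i)} .
\]
Summing over $i$, we get $|\varrho_z(h)|\le C\sqrt r\,\|\nabla h\|_{L^2(O)}$, locally uniformly in $z$. So $z\mapsto\varphi_j(\varrho_z)$ is a Gaussian harmonic function with locally bounded mean and variance, and $\E N_j^2\le C$. Since $\varrho_z$ has zero mass, $N_j$ does not involve $\mathbf c$ or the constant $Q\log|\delta_j|$. Moreover $(\sum_jN_j^2)^{1/2}$ is $C\sqrt r$-Lipschitz for $\|\cdot\|_\nabla$, because the charts have disjoint images. For small $r$, Gaussian concentration therefore gives $\E\exp(4\Lambda\sum_jN_j^2)\le C^m$.

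Next, by Lemma~\ref{lem:disk}, the conditional expectation of the weight $e^{-\mu A}$ given the field outside the sets $f_j(B_i)$ is at most $C_r^m\exp(-c\sum_{i,j}(u_{ij})_+^2)$. Here $c$ does not depend on $r$. Choose $r$ such that $2C\Lambda r\le c/2$, with $C$ as in~\eqref{eq:major}. By the Cauchy--Schwarz inequality,
\[
\E\Big[e^{\Lambda\sum_j\|\hat b_j\|_Z^2}e^{-\mu A}\Big]\le C^m\,\E\Big[e^{-\frac c2(u_{11})_+^2}\Big]^{1/2}.
\]
This proves the claim for $P^W_{D',0}$. On the sphere, $u_{11}$ is $\mathbf c$ plus a fixed Gaussian variable, so the right-hand side is integrable against $e^{s\mathbf c}d\mathbf c$.
\end{proof}

\subsection{Comparison with a reference measure}
Fix smooth bounded open sets $V\Subset U$ and a compact set $K\subset V$, and put $P_*=P^V_{U,0}$. Fix $\chi\in C_c^\infty(U;[0,1])$ equal to $1$ on $\overline V$, and a compact neighborhood $Z\subset U$ of its support. For harmonic $b$ we have $\|\chi b\|_\nabla\le C\|b\|_Z$.

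Let $\cF(K)$ be the set of functionals $F=\exp(\sum_i\int_{I_i}g_i\,dL^a)$. The sum is finite, the $I_i\subset K$ are analytic arcs or curves, and the $g_i\geq0$ are continuous. These functionals are increasing, and $\cF(K)$ is stable under positive powers.

\begin{lemma}\label{lem:local}
For each $p>1$ there is $C$ such that, for all $F\in\cF(K)$ and all harmonic functions $b\le\hat b$ on $U$,
\begin{align}
E_{U,b}[F]&\le Ce^{C\|\hat b\|_Z^2}\,E_*[F^p]^{1/p},\label{eq:up}\\
E_*[F]&\le Ce^{C\|b\|_Z^2+Cv(b)}\,E_{U,b}[F^p]^{1/p}.\label{eq:down}
\end{align}
\end{lemma}

\begin{proof}
Write $X=X^U$, and let $\mathcal D_h=\exp(\langle X,h\rangle_\nabla-\frac12\|h\|_\nabla^2)$ be the Cameron--Martin density.

\emph{Proof of~\eqref{eq:up}.} Since $e^{-\mu A(U\setminus V)}$ is decreasing, the FKG inequality gives $E_{U,b}[F]\le E^V_{U,b}[F]$.

Let $u$ be the continuous function that equals $\hat b-b$ on $\overline V$, is harmonic in $U\setminus\overline V$ and vanishes on $\partial U$. As $\hat b-b$ is non-negative and harmonic in $U$, we have $u\le\hat b-b$, so $u$ is superharmonic. Thus $\langle X,u\rangle_\nabla=X(\varrho)$ for a positive measure $\varrho$, and $\mathcal D_u$ is increasing. The FKG inequality gives $E^V_{U,b}[F]\le E^V_{U,b+u}[F]=E^V_{U,\hat b}[F]$.

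Finally, with $h=\chi\hat b$, we have $E^V_{U,\hat b}[F]=E_*[F\mathcal D_h]/E_*[\mathcal D_h]$. The density of $P_*$ with respect to the law of $X$ is bounded. So H\"older's inequality bounds the numerator by $Ce^{C\|h\|_\nabla^2}E_*[F^p]^{1/p}$, and Jensen's inequality bounds the denominator below by $e^{-C-C\|h\|_\nabla^2}$.

\emph{Proof of~\eqref{eq:down}.} Put $\tilde b=(1-\chi)b$. It vanishes on $V$, and $v(\tilde b)\le v(b)+v(0)$. Let
\[
J(F)=\E\big[(Fe^{-\mu A(U)})(X+\tilde b)\big].
\]
A shift by $\chi b$ and H\"older's inequality give
\begin{equation}\label{eq:J1}
J(F)\le e^{C\|b\|_Z^2}E_{U,b}[F^p]^{1/p}.
\end{equation}

Choose a smooth open set $V_0$ with $K\subset V_0\Subset V$, and let $D=U\setminus\overline{V_0}$. Given $X$ on $\overline{V_0}$, we have $X=X^D+\eta$ in $D$, where $\eta$ is harmonic and vanishes on $\partial U$. Put $R=(\max_{\partial V}\eta)_+$. Let $h_1\in H^1_0(D)$ be equal to $1$ on $\partial V$ and harmonic elsewhere in $D$. By the maximum principle, $\eta\le Rh_1$ on $U\setminus V$. The entropy inequality for the shift of $X^D$ by $-Rh_1$, together with $r_D\le r_U$, yields
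\[
\E\big[e^{-\mu A_{X+\tilde b}(U\setminus V)}\,\big|\,X|_{\overline{V_0}}\big]\ge e^{-CR^2-\mu v(\tilde b)} .
\]
Both $e^{-\mu A(V)}$ and $e^{-\mu A(U\setminus V)}$ are decreasing functionals of $X^D$, while $F$ is determined by $X|_{\overline{V_0}}$. The FKG inequality for $X^D$ therefore gives
\begin{equation}\label{eq:J2}
E_*\big[Fe^{-CR^2}\big]\le Ce^{\mu v(\tilde b)}J(F).
\end{equation}

By Lemma~\ref{lem:major} with $\Gamma=\partial V_0$, we have $E_*[e^{\Lambda R^2}]<\infty$ for all $\Lambda$. Hence $E_*[F]\le CE_*[F^pe^{-CR^2}]^{1/p}$. Applying~\eqref{eq:J2} and~\eqref{eq:J1} to $F^p$ proves~\eqref{eq:down} with exponent $p^2$, and $p>1$ is arbitrary.
\end{proof}

\begin{proposition}\label{prop:comp}
Let $\sP,\sP'$ be Liouville measures with the same $\gamma$ and $\mu$. Let $f,g$ be charts for $\sP,\sP'$ respectively, defined near a compact set $K$. For each $p>1$ there is $C$ such that
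\[
\sE[F(f^*\varphi)]\le C\,\sE'[F(g^*\varphi)^p]^{1/p}\qquad\text{for all }F\in\cF(K).
\]
\end{proposition}
\begin{proof}
Choose $K\subset V\Subset U$ such that both charts are defined near $\overline U$. The Markov property, \eqref{eq:up} and Lemma~\ref{lem:major} give $\sE[F(f^*\varphi)]\le CE_*[F^p]^{1/p}$.

Now apply~\eqref{eq:down} to $F^p$ and average over the harmonic function $b$ associated with $(\sP',g)$. Since $\|b\|_Z$ and $v(b)$ are almost surely finite, we get $\sE'[F(g^*\varphi)^{p^2}]\ge c\,E_*[F^p]^p$ with $c>0$. This is the claim with exponent $p^2$.
\end{proof}

\subsection{Universality of the threshold}
Let $\cC_y=(-y,y)\times\Sp$, with points $(\tau,x)$ and complex coordinate $\tau+ix$. Put $\cC=\cC_1$ and $\Sigma_0=\{0\}\times\Sp$, and write $\sP_\cC=P_{\cC,0}$. Define
\[
\nu_*(a)=\sup\big\{\nu\ge0:\ \sE_\cC[e^{\nu L^a(\Sigma_0)}]<\infty\big\},\qquad\nu_*=\nu_*(\beta).
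\]

We will repeatedly open a closed curve $\Sigma$ as follows. Partition it into $n$ sets, each a finite union of arcs, and let $\Sigma_{(j)}$ be the closure of what remains after removing the $j$-th set. By convexity,
\begin{equation}\label{eq:gap}
e^{\nu L^a(\Sigma)}\le\frac1n\sum_{j=1}^n\exp\Big(\frac{n\nu}{n-1}L^a(\Sigma_{(j)})\Big)\qquad(\nu\ge0).
\end{equation}
The same inequality holds for several curves opened simultaneously, and if arcs that are left intact are added.

\begin{proposition}\label{prop:univ}
Let $\sP$ be a Liouville measure, and let $\Sigma\subset\Omega$ be a non-empty finite disjoint union of analytic arcs and Jordan curves. Put $\nu_\Sigma(a)=\sup\{\nu\ge0:\sE[e^{\nu L^a(\Sigma)}]<\infty\}$. Then $\nu_\Sigma(\beta)=\nu_*$. For every $a$, if $\nu_*(a)\in\{0,\infty\}$ then $\nu_\Sigma(a)=\nu_*(a)$.
\end{proposition}
\begin{proof}
Take $a=\beta$. A finite disjoint union of analytic arcs is the image of disjoint segments of $i(0,2\pi)$ under a chart with disconnected domain. The same segments project onto a subset of $\Sigma_0$. Proposition~\ref{prop:comp} and~\eqref{eq:cov} then give $\nu_\Sigma\ge\nu_*$ for such unions, and~\eqref{eq:gap} extends this to all $\Sigma$.

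Conversely, any proper closed sub-arc of $\Sigma_0$ and any sub-arc of $\Sigma$ are conformal images of a common segment. So Proposition~\ref{prop:comp} and~\eqref{eq:gap} give $\nu_*\ge\nu_\Sigma$.

For $a\ne\beta$ the only change is the weight $|f'|^{1-2\Delta_a}$ in~\eqref{eq:cov}, which is bounded above and below.
\end{proof}

\section{The critical coupling}\label{sec:critical}
In this section $X=X^\cC$. Up to a positive constant, $\sE_\cC[e^{\nu L^a(\Sigma_0)}]$ equals $\E[e^{\nu L^a(\Sigma_0)-\mu A(\cC)}]$.

\subsection{Exploring the field towards the defect}
For $y\in(0,1]$, let $\fF_y$ be generated by $X$ outside $\cC_y$. In $\cC_y$ write $X=X^{\cC_y}+h^y$, with $h^y$ harmonic. Separation of variables gives
\begin{equation}\label{eq:Gline}
G_{\cC_y}\big((0,x),(0,x')\big)=\frac12\sum_{k\in\Z}\frac{\tanh(ky)}ke^{ik(x-x')},
\end{equation}
where the term $k=0$ is read as $y$.

Let $\rho(y)=r_{\cC_y}(0,x)$. Comparison with a disk and with a half-cylinder shows that $d\le r_{\cC_y}\le2\sinh d$ at distance $d$ from $\partial\cC_y$. In particular $y\le\rho(y)\le3y$. By~\eqref{eq:Gline},
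\[
\frac{d\log\rho}{dy}=\frac12\sum_{k\in\Z}\cosh^{-2}(ky)\in\Big[\frac1{2y},\frac3{2y}\Big].
\]
We use $t=-\log\rho(y)\in[t_0,\infty)$ as time, where $t_0=-\log\rho(1)$, and set
\[
\theta_t=e^t\Big|\frac{dy}{dt}\Big|\in\Big[\frac29,2\Big],\qquad m_t(x)=h^y(0,x),\qquad Y_t(x)=m_t(x)-Qt .
\]
Thus $e^{\gamma Y_t(x)}$ is the typical area of a box of size $y$ at the point $x$ of the defect.

Each $m(x)$ is a standard Brownian motion. By~\eqref{eq:Gline}, Parseval's identity and $\cosh^{-2}\le1$, every adapted $g$ satisfies
\begin{equation}\label{eq:bracket}
d\Big\langle\int_{t_0}^{\,\cdot}\!\int g_{t'}(x)\,dm_{t'}(x)\,dx\Big\rangle_t\le\pi\,\theta_te^{-t}\int g_t(x)^2\,dx\,dt .
\end{equation}
Moreover, by~\eqref{eq:beta},
\begin{equation}\label{eq:mart}
\E[L(\Sigma_0)\,|\,\fF_y]=e^t\int e^{\beta Y_t(x)}dx ,
\end{equation}
and this martingale converges almost surely to $L(\Sigma_0)$.

\subsection{The bulk potential near the defect}
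We first replace the area by a functional of $Y$. Let $g(u)=e^{\min(u,0)}+u_+$, which is convex.

\begin{lemma}\label{lem:laplace}
Let $\hat A=r_D^{-\gamma^2/2}A_{X^D}$. Let $\lambda\ge0$ be bounded and $u$ measurable. Then
\[
-\log\E\,e^{-\int\lambda e^u\,d\hat A}\ge\mathfrak p\int\lambda\,g(u),\qquad\mathfrak p\coloneqq\inf_{z:\lambda(z)>0}\E\exp\Big(-\int\lambda\,\big(e^{\gamma^2G_D(z,\cdot)}-1\big)d\hat A\Big).
\]
\end{lemma}
\begin{proof}
By monotone convergence we may assume that $u$ is bounded above. Denote the left-hand side by $\Psi(u)$. For $0\le\lambda'\le\lambda$, let $\langle\cdot\rangle_{\lambda'}$ be the expectation tilted by $e^{-\int\lambda'd\hat A}$. Girsanov's theorem and the FKG inequality for $X^D$ give, for $k\ge0$ vanishing where $\lambda$ does,
\[
\Big\langle\int k\,d\hat A\Big\rangle_{\lambda'}=\int k(z)\Big\langle e^{-\int\lambda'(e^{\gamma^2G_D(z,\cdot)}-1)d\hat A}\Big\rangle_{\lambda'}d^2z\ge\mathfrak p\int k .
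\]
Put $u_0=\min(u,0)$. Differentiating along $\lambda'=\xi\lambda e^{u_0}$ for $\xi\in[0,1]$, we get $\Psi(u_0)\ge\mathfrak p\int\lambda e^{u_0}$. By log-concavity, $\Psi$ lies above its tangent at $u_0$. Hence
\[
\Psi(u)\ge\Psi(u_0)+\Big\langle\int\lambda u_+\,d\hat A\Big\rangle_{\lambda e^{u_0}}\ge\mathfrak p\int\lambda\,(e^{u_0}+u_+).\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:area}
Let $q>1$, $M>0$ and $\eps\in(0,1)$. There is $\varpi>0$ such that
\[
\E\big[e^{q(\cA_\infty-\mu A(\cC))}\big]\le1,\qquad\text{where}\quad\cA_t\coloneqq2\varpi\mu\int_{t_0}^t\theta_{t'}e^{t'}\!\int\min\big(e^{\gamma Y_{t'}(x)},M\big)\,dx\,dt' .
\]
For $\gamma\le\frac12$ one can take, with an absolute constant $C$,
\begin{equation}\label{eq:varpi}
\varpi=e^{-Cq\eps\gamma^2\mu M}\,\frac{(1-\eps)(\eps/6)^{\gamma^2/2}}{1+\gamma^2/2}.
\end{equation}
\end{proposition}

\begin{proof}
\emph{One layer.} Let $S_y=\{e^{-\eps}y<|\tau|<y\}$. Conditionally on $\fF_y$, apply Lemma~\ref{lem:laplace} in $D=\cC_y$ with
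\[
\lambda=q\mu M\rho^{-2}\Big(\frac{y-|\tau|}\rho\Big)^{\gamma^2/2}\mathbf 1_{S_y}\le q\mu My^{-2},\qquad u=\gamma(h^y-Qt)-\log M .
\]
Since $r_{\cC_y}\ge y-|\tau|$ and $\gamma Q=2+\frac{\gamma^2}2$, we have $q\mu A(S_y)\ge\int\lambda e^u\,d\hat A$.

The function $u$ is harmonic. So $u(0,\cdot)$ is the average of $u(\tau,\cdot)$ and $u(-\tau,\cdot)$, convolved with a probability kernel. Jensen's inequality gives
\[
M\int\big(g(u(\tau,x))+g(u(-\tau,x))\big)dx\ge2M\int g(u(0,x))\,dx\ge2\int\min(e^{\gamma Y_t(x)},M)\,dx .
\]
Let $\mathfrak p_0$ be a lower bound for $\mathfrak p$ that is uniform in $y$, and put $\varpi=\mathfrak p_0(1-\eps)(\eps/6)^{\gamma^2/2}/(1+\gamma^2/2)$. Integrating in $\tau$ and using $\rho\le3y$, we obtain
\begin{equation}\label{eq:layer}
\E\big[e^{-q\mu A(S_y)}\,|\,\fF_y\big]\le e^{-q\mathfrak a(y)},\qquad\mathfrak a(y)=2\varpi\mu\,\eps y\rho^{-2}\int\min(e^{\gamma Y_t(x)},M)\,dx .
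\end{equation}

\emph{All layers.} For $o\in[0,\eps)$ let $y_k=e^{-o-k\eps}$, $k\geq0$. The layers $S_{y_k}$ are disjoint, and $A(S_{y_k})$ is $\fF_{y_{k+1}}$-measurable. Iterating~\eqref{eq:layer} gives
\[
\E\exp\Big(q\sum_k\mathfrak a(y_k)-q\mu A(\cC)\Big)\le1 .
\]
The average of $\sum_k\mathfrak a(y_k)$ over $o$ is $\int_0^1\mathfrak a(y)\frac{dy}{\eps y}=\cA_\infty$. Jensen's inequality in $o$ gives the desired bound.

\emph{Positivity of $\mathfrak p_0$.} Write $G=G_{\cC_y}$. It suffices to show that $y^{-2}\int_{S_y}(e^{\gamma^2G(z,\cdot)}-1)d\hat A$ is tight, uniformly in $y$ and $z\in S_y$. Let $d\le y$ be the distance from $z$ to $\partial\cC_y$. On $B(z,d/2)$ we have $G(z,\cdot)\le\log\frac d{|z-\cdot|}+C$. By the maximum principle $G(z,\cdot)\le C$ outside this disk, so the outside contributes at most $Cy^{-2}\int G(z,\cdot)\le C$ in expectation.

For the inside, write $X^{\cC_y}=X^{B(z,d)}+\eta$. The harmonic function $\eta$ has bounded variance on $B(z,3d/4)$, so its supremum on $B(z,d/2)$ is tight. By scaling, the contribution is at most $Ce^{\gamma\sup\eta}$ times a copy of $\int_{\frac12\D}|w|^{-\gamma^2}dA_{X^\D}$. This integral is almost surely finite because $\gamma<Q$~\cite{DKRV}.

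\emph{Small $\gamma$.} The Green function of the strip of width $2y$ is at most $\log\coth\frac{\pi|x-x'|}{4y}$. Summing over images gives
\[
G\le\log_+\frac y{|x-x'|}+Ce^{-|x-x'|/y},
\]
where $|x-x'|$ is the distance in $\Sp$. Hence $\int_{S_y}(e^{G(z,\cdot)/2}-1)\le C\eps y^2$. For $\gamma\le\frac12$, convexity gives $e^{\gamma^2G}-1\le2\gamma^2(e^{G/2}-1)$. Jensen's inequality then yields $\mathfrak p\ge e^{-Cq\eps\gamma^2\mu M}$, which is~\eqref{eq:varpi}.
\end{proof}

\subsection{The defect as a boundary term}
Let $q,M,\varpi$ be as in Proposition~\ref{prop:area}, and put $p=q/(q-1)$.

\begin{proposition}\label{prop:ito}
Let $\psi\ge0$ be a smooth function on $\R$, bounded together with its first two derivatives. Assume that $\psi(Y)\ge\nu_0e^{\beta Y}$ on some half-line $Y\le Y_1$, and that
\begin{equation}\label{eq:super}
\frac12\psi''-Q\psi'+\psi+\frac\pi2\theta\,(\psi')^2\le2p\varpi\mu\,\theta\min(e^{\gamma Y},M)\qquad\text{for all }Y\in\R,\ \theta\in\big[\tfrac29,2\big].
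\end{equation}
Then $\nu_*\ge\nu_0/p$.
\end{proposition}

\begin{proof}
Let $\Psi_t=e^t\int\psi(Y_t(x))\,dx$. By It\^o's formula,
\[
d\Psi_t=e^t\int\Big(\frac12\psi''-Q\psi'+\psi\Big)(Y_t)\,dx\,dt+e^t\int\psi'(Y_t)\,dm_t\,dx .
\]
By~\eqref{eq:bracket}, $d\langle\Psi\rangle_t\le\pi\theta_te^t\int\psi'(Y_t)^2dx\,dt$. So~\eqref{eq:super} shows that $\exp(\Psi_t-p\cA_t)$ is a positive supermartingale.

By Girsanov's theorem, $e^t\,\E[e^{\beta Y_t(x)}\mathbf 1_{Y_t(x)>Y_1}]$ is a constant times the probability that a Brownian motion with drift $\beta-Q<0$ exceeds $Y_1$ at time $t$. It therefore tends to $0$. Together with~\eqref{eq:mart}, this gives $\liminf\Psi_t\ge\nu_0L(\Sigma_0)$ almost surely along a subsequence. By Fatou's lemma, $\E[e^{\nu_0L(\Sigma_0)-p\cA_\infty}]<\infty$. Finally,
\[
\E\big[e^{\frac{\nu_0}pL(\Sigma_0)-\mu A(\cC)}\big]\le\E\big[e^{\nu_0L(\Sigma_0)-p\cA_\infty}\big]^{1/p}\,\E\big[e^{q(\cA_\infty-\mu A(\cC))}\big]^{1/q}<\infty .\qedhere
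\]
\end{proof}

\begin{proposition}\label{prop:lower}
We have $\nu_*>0$, and $\nu_*(a)=\infty$ for $a<\beta$. Moreover $\liminf_{\gamma\to0}\gamma\,\nu_*\mu^{-\beta/\gamma}\ge4/\sqrt\pi$.
\end{proposition}

\begin{proof}
Given parameters $B,\sigma>0$, $T\geq1$ and $Y_0\in\R$, put
\[
z=e^{\beta(Y-Y_0)},\qquad\psi_0=B(z+\sigma z^{3/2}),\qquad M=e^{\gamma Y_0}(2T)^{\gamma/\beta}.
\]
By~\eqref{eq:beta}, the operator $\frac12\partial^2-Q\partial+1$ annihilates $z$ and multiplies $z^{3/2}$ by $\frac38\beta^2-\frac12\le-\frac13$.

Let $\psi=\Xi\circ\psi_0$, where $\Xi$ is smooth, concave and non-decreasing. We choose $\Xi$ so that $\psi=\psi_0$ for $z\le T$ and $\psi$ is constant for $z\ge2T$. Then we may take $\nu_0=Be^{-\beta Y_0}$. If $\sigma\sqrt{2T}\le1$ then $\psi\le4BT$, and~\eqref{eq:super} follows from
\begin{multline}\label{eq:check}
-\frac{B\sigma}3z^{3/2}\mathbf 1_{z\le T}+4BT\,\mathbf 1_{z>T}+\frac\pi2\theta B^2\beta^2z^2\Big(1+\frac32\sigma\sqrt z\Big)^2\mathbf 1_{z\le2T}\\
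\le2p\varpi\mu e^{\gamma Y_0}\,\theta\min(z,2T)^{\gamma/\beta}.
\end{multline}

\emph{Positivity.} Take $Y_0=0$, $T=1$, $\sigma=\eps=\frac12$ and $q=2$. This fixes $M$ and $\varpi>0$. For small $B$, the left-hand side of~\eqref{eq:check} is negative when $z\le1$. For $z>1$ it is $O(B)$, while the right-hand side is bounded below. So~\eqref{eq:check} holds for small $B$, and $\nu_*>0$.

\emph{Relevant exponents.} Let $a<\beta$ and $Q'=\frac1a+\frac a2>Q$. The construction just given, with $(a,Q')$ in place of $(\beta,Q)$, produces a solution $\psi$ of~\eqref{eq:super} with $Q'$ in place of $Q$. For any $u\in\R$ put $Y'_t=m_t-Q't+u$. From some deterministic time on we have $Y'_t\le Y_t$. From that time on, $\exp(e^t\int\psi(Y_t')\,dx-p\cA_t)$ is a supermartingale with bounded initial value. Since $e^t\int e^{aY'_t}dx=e^{au}\E[L^a(\Sigma_0)|\fF_y]$, the proof of Proposition~\ref{prop:ito} gives $\nu_*(a)\ge\nu_0e^{au}/p$. Let $u\to\infty$.

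\emph{Small $\gamma$.} Here $\beta=\frac\gamma2(1+O(\gamma^2))$. Fix $\eta\in(0,\frac12)$ and take
\[
\mu e^{\gamma Y_0}=\gamma^{-2},\qquad B=B_0\gamma^{-2},\qquad B_0=(1-\eta)\frac4{\sqrt\pi},
\]
so that $\frac\pi8B_0^2=2(1-\eta)^2$. Choose $T$ large, and then $\sigma\le(2T)^{-1/2}$ small, so that
\begin{equation}\label{eq:choice}
\frac{18B_0}T+2(1-\eta)^2\Big(1+\frac32\sigma\sqrt{2T}\Big)^2<2(1-\eta).
\end{equation}
Choose $q$ such that $p\le1+\eta$. The quantity $\gamma^2\mu M=(2T)^{\gamma/\beta}$ stays bounded as $\gamma\to0$. So by~\eqref{eq:varpi} we can fix $\eps$ such that $\varpi\ge1-\eta$ for all small $\gamma$.

Since $B\beta^2\le1$, there is $z_1>0$, independent of $\gamma$, such that the left-hand side of~\eqref{eq:check} is negative for $z\le z_1$. For $z\in[z_1,2T]$, multiply~\eqref{eq:check} by $\gamma^2/(\theta z^2)$. The left-hand side is then at most the left-hand side of~\eqref{eq:choice} plus $o(1)$. The right-hand side is at least $2(1-\eta)-o(1)$. Both errors are uniform in $z$ and $\theta$. The case $z>2T$ follows from the case $z=2T$.

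So~\eqref{eq:check} holds for small $\gamma$, and
\[
\nu_*\ge\frac{B_0}{1+\eta}\,\gamma^{-2}(\gamma^2\mu)^{\beta/\gamma}=\frac{1-\eta}{1+\eta}\cdot\frac{4+o(1)}{\gamma\sqrt\pi}\,\mu^{\beta/\gamma}.
\]
It remains to let $\eta\to0$.
\end{proof}

\subsection{Divergence at strong coupling}
Write $X$ as the sum of a Dirichlet GFF in $\cC\setminus\Sigma_0$ and of the harmonic extension of its trace on $\Sigma_0$. The extension multiplies the $k$-th Fourier mode by
\[
s_k(\tau)=\frac{\sinh(k(1-|\tau|))}{\sinh k}\le e^{-|k\tau|}.
\]
For $\delta\in(0,1)$ and $u\in\R$, let $\sQ_{\delta,u}$ be the Gaussian law obtained by two changes. First we give the trace the covariance~\eqref{eq:Gline} with $y=\delta$. Then we add the function
\[
h(\tau)=u(1-|\tau|)+Q\log\frac{1+\delta}{|\tau|+\delta}.
\]

\begin{lemma}\label{lem:trial}
As $\delta\to0$ with $u$ fixed, $\sQ=\sQ_{\delta,u}$ satisfies
\[
H(\sQ\,|\,\mathrm{Law}(X))\le\frac{Q^2+2+o(1)}\delta,\qquad\sE_\sQ A(\cC)\le\frac{4\pi\,2^{\gamma^2}e^{\gamma u}+o(1)}\delta,
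\]
and $\sE_\sQ L^a(\Sigma_0)\ge2\pi e^{au}\delta^{-2\Delta_a}$.
\end{lemma}

\begin{proof}
The variance of the $k$-th mode of the trace is multiplied by $t_k=\tanh(k\delta)/\tanh k\le1$, with $t_0=\delta$. This costs the entropy
\[
\frac12\sum_{k\in\Z}(t_k-1-\log t_k)\le\frac12\log\frac1\delta+\sum_{k\ge1}\log\coth(k\delta)\le\frac12\log\frac1\delta+\frac{\pi^2}{8\delta}\le\frac2\delta .
\]
The shift costs $\frac12\|h\|_\nabla^2=\int_0^1(h')^2=(Q^2+o(1))/\delta$.

The expected length is $2\pi e^{ah(0)}\rho(\delta)^{a^2/2}$. Since $\rho(\delta)\ge\delta$, it is at least $2\pi e^{au}\delta^{a^2/2-aQ}$.

For the area, take $\tau>0$. Since $\tanh\xi\le1-e^{-2\xi}$, the extension of the new trace has variance at most
\[
\frac\delta2+\sum_{k\ge1}\frac{(1-e^{-2k\delta})e^{-2k\tau}}k\le\frac12+\log\frac{\tau+\delta}\tau .
\]
Also $r_{\cC\setminus\Sigma_0}\le2\sinh\tau\le4e^{-1/2}\tau$. The expected area therefore has density at most
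\[
e^{\gamma h}\big(4(|\tau|+\delta)\big)^{\gamma^2/2}=2^{\gamma^2}(1+\delta)^{\gamma Q}e^{\gamma u(1-|\tau|)}(|\tau|+\delta)^{-2}.
\]
Integrating over $\cC$ gives the claim.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:semi}]
For $\nu>0$, the entropy inequality and Lemma~\ref{lem:trial} give
\[
\log\E\big[e^{\nu L^a(\Sigma_0)-\mu A(\cC)}\big]\ge2\pi\nu e^{au}\delta^{-2\Delta_a}-\frac{4\pi2^{\gamma^2}\mu e^{\gamma u}+Q^2+2+o(1)}\delta .
\]
If $a>\beta$ then $2\Delta_a>1$, and letting $\delta\to0$ shows that $\nu_*(a)=0$. If $a=\beta$, choose $u$ with $4\pi\mu e^{\gamma u}=Q^2$ and let $\delta\to0$. This gives
\begin{equation}\label{eq:upper}
\nu_*\,\mu^{-\beta/\gamma}\le\frac{(1+2^{\gamma^2})Q^2+2}{2\pi}\Big(\frac{4\pi}{Q^2}\Big)^{\beta/\gamma}.
\end{equation}

With Propositions~\ref{prop:lower} and~\ref{prop:univ}, this proves all the statements on finiteness and divergence. A shift of $\mathbf c$ shows that the law of $\mu^{\beta/\gamma}L(\Sigma)$ under $\mathbf P$ does not depend on $\mu$. So $\kappa_*=\nu_*\mu^{-\beta/\gamma}$ depends only on $\gamma$. Holomorphy follows by dominated convergence, and M\"obius covariance follows from that of $\mathbf P$ and from~\eqref{eq:cov}.

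Finally, the right-hand side of~\eqref{eq:upper} is equivalent to $4/(\gamma\sqrt\pi)$ as $\gamma\to0$, which matches Proposition~\ref{prop:lower}.
\end{proof}

\section{Implications for fusion and cusps}\label{sec:fusion}

\subsection{Many small copies of a defect}
We keep the notation $K\subset V\Subset U$ and $P_*$ of Section~\ref{sec:comparison}. Let $\sP=P_{D,0}$. Let $f_j(w)=\delta_jw+w_j$, $1\le j\le m$, be charts with disjoint images, defined on a fixed neighborhood of $\overline U$. Put $\varphi_j=f_j^*\varphi$.

\begin{lemma}\label{lem:pack}
Let $p>1$ and $F\in\cF(K)$.
\begin{enumerate}
\item We have $\sE[\prod_jF(\varphi_j)]\le(CE_*[F^p]^{1/p})^m$.
\item Suppose that $U$ is a disk and that there is a Gaussian law $\sQ$ with $H(\sQ|\sP)\le C_0m$. Suppose also that under $\sQ$ each $\varphi_j$ has, on $\overline U$, mean bounded by $C_0$ in absolute value and covariance at most $\log\frac1{|w-w'|}+C_0$. Then
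\[
\log\sE\Big[\prod_jF(\varphi_j)\Big]\ge m\big(p\log E_*[F^{1/p}]-C\big).
\]
\end{enumerate}
The constants $C$ do not depend on $F$, $m$ or the charts. The second one depends on $C_0$.
\end{lemma}

\begin{proof}
By the Markov property, $\sE[\prod_jF(\varphi_j)]=\sE[\prod_jE_{U,b_j}[F]]$. Item (1) follows from~\eqref{eq:up} and Lemma~\ref{lem:major}.

For item (2), the entropy inequality and~\eqref{eq:down} bound the logarithm below by
\[
\sum_j\Big(p\log E_*[F^{1/p}]-C-C\,\sE_\sQ\big[\|b_j\|_Z^2+v(b_j)\big]\Big)-C_0m .
\]
Under $\sQ$, the variable $b_j(z)=\varphi_j(\omega_z)$ is Gaussian with bounded mean. Its variance is at most
\[
C_0+\iint\log\frac1{|w-w'|}\,\omega_z(dw)\,\omega_z(dw')=C_0-\log r_U(z).
\]
This bounds $\sE_\sQ v(b_j)$. By the mean value property it also bounds $\sE_\sQ\|b_j\|_Z^2$.
\end{proof}

We will check the entropy condition by means of
\begin{equation}\label{eq:entropy}
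H(\sQ|P_{D,0})\le H(\sQ\,|\,\mathrm{Law}(X^D))+\mu\,\sE_\sQ A(D),
\end{equation}
which holds because the normalizing constant is at most $1$.

\subsection{Fusion of two defects}
\begin{proof}[Proof of Theorem~\ref{thm:fusion}]
Let $\Sigma_\eps=\{\eps\}\times\Sp$. Apply Proposition~\ref{prop:comp} to a fixed closed annulus that contains all the curves. Its constant does not depend on $\eps$, and the hypotheses on the couplings are strict inequalities. So all the estimates below may be proved under $\sP_\cC$, for $\Sigma_0$ and $\Sigma_\eps$.

\emph{Item (1).} Let $0<\nu<\nu_*$. We claim that $\sE_\cC[e^{\nu L(\Sigma_\eps)}]$ is bounded as $\eps\to0$. By~\eqref{eq:gap} with $n$ large, we may replace $\Sigma_\eps$ by a translate of a fixed proper arc, and $\nu$ by some $\nu'<\nu_*$. The claim then follows from Lemma~\ref{lem:pack}(1) with $m=1$, and from Proposition~\ref{prop:univ} applied to $P_*$.

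By convexity, $e^{\nu_1L(\Sigma)+\nu_2L(\Sigma^\eps)}$ is therefore bounded in $L^p(\mathbf P)$ for some $p>1$. Since $L(\Sigma^\eps)\to L(\Sigma)$ in probability, item (1) follows.

\emph{Item (2), upper bound.} Fix $n$ such that $\nu'\coloneqq\frac n{n-1}\max(\nu_1,\nu_2)<\nu_*$. Let $m=\lfloor1/\eps\rfloor$ and $\delta=2\pi/m$. Cut each of the two circles into $nm$ equal arcs, and apply~\eqref{eq:gap}, removing every $n$-th arc. What remains is a family of $2m$ translates of $\delta I$, where $I=i[0,\frac{n-1}n]$. Their mutual distances are at least $\delta/(4\pi n)$.

So Lemma~\ref{lem:pack}(1) applies, with $F=e^{\nu'L(I)}$ and a thin neighborhood $U$ of $I$ that depends only on $n$. For $p$ close to $1$ we have $E_*[F^p]<\infty$. This gives the bound $C^{2m}$.

\emph{Item (2), lower bound.} Take $U=2\D$, $V=\frac32\D$ and $K=\overline\D$. For $\xi\in[0,\frac12]$ let
\[
I_\xi=\xi+i[-\tfrac12,\tfrac12],\qquad F_\xi=e^{\nu_1L(I_0)+\nu_2L(I_\xi)} .
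\]
Fix $p>1$ with $(\nu_1+\nu_2)/p>\nu_*$. Then $E_*[F_0^{1/p}]=\infty$ by Proposition~\ref{prop:univ}. By Fatou's lemma, $E_*[F_\xi^{1/p}]\to\infty$ as $\xi\to0$.

Given $\xi>0$, put $\delta=\eps/\xi$ and $m=\lfloor1/\delta\rfloor$, and let $f_j(w)=\delta w+5i\delta j$. Then
\[
e^{\nu_1L(\Sigma_0)+\nu_2L(\Sigma_\eps)}\ge\prod_{j=1}^mF_\xi(\varphi_j).
\]
We check the hypotheses of Lemma~\ref{lem:pack}(2) for $\sQ=\sQ_{\delta,0}$, with a constant $C_0$ independent of $\delta$ and $\xi$. The entropy bound follows from Lemma~\ref{lem:trial} and~\eqref{eq:entropy}. The mean of $\varphi_j$ is $h+Q\log\delta=O(1)$. The covariance of $\sQ$ is
\[
G_\cC-\frac12\sum_kc_k\,s_k(\tau)s_k(\tau')\cos k(x-x'),\qquad c_k=\frac{\tanh k-\tanh(k\delta)}k .
\]
On $f_j(\overline U)$ we have $s_k(\tau)s_k(\tau')\cos k(x-x')=1+O((1+|k|)\delta)$. Also $0\le c_k\le2e^{-2|k|\delta}/|k|$ for $k\neq0$. So the subtracted term equals
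\[
\frac12\sum_kc_k+O(1)=\log\frac{\rho(1)}{\rho(\delta)}+O(1)=\log\frac1\delta+O(1).
\]
Hence $\varphi_j$ has covariance $\log\frac1{|w-w'|}+O(1)$, as required.

Now fix $\xi$ so small that $p\log E_*[F_\xi^{1/p}]\ge C+1$, where $C$ is the constant of Lemma~\ref{lem:pack}(2). The lemma bounds the logarithm of the expectation below by $\lfloor\xi/\eps\rfloor$ for all small $\eps$.
\end{proof}

\subsection{Cusps}
\begin{proof}[Proof of Theorem~\ref{thm:cusp}]
The first statement follows from Theorem~\ref{thm:main} and the Cauchy--Schwarz inequality.

For the second, shorten the segments so that they lie in a small disk around the vertex that contains no insertion. By Proposition~\ref{prop:comp} it suffices to prove the following for every $\nu>\nu_*/2$: under $\sP=P_{\D,0}$, the expectation is infinite for the segments $[0,\frac12]$ and $e^{i\vartheta}[0,\frac12]$, provided that $\vartheta$ is small.

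Take $U=B(2,1)$, $V=B(2,\frac34)$ and $K=\overline{B(2,\frac12)}$. Let $I=[\frac74,\frac94]$ and $F_\vartheta=e^{\nu L(I)+\nu L(e^{i\vartheta}I)}$. As before, for some $p>1$ we have $E_*[F_\vartheta^{1/p}]\to\infty$ as $\vartheta\to0$. We use the charts $f_j(w)=4^{-j}w$ for $2\le j\le n$. The weight of the defect is at least $\prod_jF_\vartheta(\varphi_j)$.

Write $X^\D(z)=W_{\log(1/|z|)}+X^\perp(z)$. Here $W$ is a Brownian motion, and $X^\perp$ is independent of $W$ with covariance
\[
\log\frac{\max(|z|,|z'|)}{|z-z'|}+\log|1-z\bar z'| .
\]
Put $T=n\log4$, and let $\zeta$ be the Ornstein--Uhlenbeck process with drift $-\zeta$ started at $0$. Let $\sQ$ be the law obtained by replacing $W_t$ with $Qt+\zeta_t$ for $t\le T$, and keeping Brownian increments afterwards.

Its entropy relative to the law of $X^\D$ is $\frac12\E\int_0^T(Q-\zeta_t)^2dt\le Cn$. The expected area has density at most $C\min(|z|^{-2},e^{2T})$, so $\sE_\sQ A(\D)\le Cn$. Each $\varphi_j$ has mean $-Q\log|w|$ and covariance $\log\frac1{|w-w'|}+O(1)$ on $\overline U$.

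So Lemma~\ref{lem:pack}(2) applies, with a constant $C$ independent of $n$ and $\vartheta$. Choose $\vartheta_0$ such that $p\log E_*[F_\vartheta^{1/p}]\ge C+1$ for all $\vartheta<\vartheta_0$. The logarithm of the expectation is then at least $n-1$ for every $n$.
\end{proof}

\end{document}
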